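\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lay}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cox}{\hfill$\Box$}

\begin{document}
\title{Failure of strong spatial mixing above the transition temperature
in the large-$q$ Potts model in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ferromagnetic $q$-state Potts model on $\Z^d$ above its transition
temperature, where weak spatial mixing is known to hold. For $d\ge3$, strong
spatial mixing in cubes is believed to break down before the transition is
reached. We prove this for every $d\ge3$ and all large $q$, on a whole interval
$[\beta_*,\beta_c)$ of inverse temperatures. The approach has a parallel in work of
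Jahnel and K\"ulske \cite{JK} on the fuzzy Kac-Potts model, in which a
conditioning acts as a dilution whose density can be tuned to a hidden
first-order transition. We also obtain a layering transition at a monochromatic
wall, and slow Glauber dynamics in the uniqueness regime.
\end{abstract}

\section{Introduction}

Uniqueness of the Gibbs measure does not by itself exclude long-range effects in
a spin system, since a conditioning may create a phase transition which the
unconditioned system does not have. For boundary conditions this is the
difference between weak spatial mixing (WSM) and strong spatial mixing (SSM).
Under WSM, the influence of the boundary on a spin decays exponentially in the
distance to the boundary. Under SSM, it decays in the distance to the place where
the boundary condition is changed. SSM is the usual hypothesis behind analyticity
and relaxation estimates which are uniform in the boundary condition
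\cite{DS,MO}.

For the ferromagnetic Potts model (PM) on $\Z^d$, WSM holds at all
$\beta<\beta_c$ by the sharpness theorem of \cite{DRT}. SSM in cubes holds in the
same range if $d=2$ \cite{MOS,EFSS,BD}, and also if $q=2$ \cite{DSS}. For large
$q$ it can fail in periodically perforated domains \cite{EFK}, but this happens
already for $d=2$ and says nothing about cubes. In the remaining case $d,q\ge3$,
SSM is believed to fail on an interval which ends at $\beta_c$. See
\cite[Section 6.3]{YK} for a recent statement of this belief, and \cite{GS,BGPZ}
for recent rapid mixing results up to $\beta_c$.

The expected obstruction is a phase transition along a face of the cube. Such
transitions are known in Shlosman's Czech models \cite{Sh}, and at special
parameter values for Ising and solid-on-solid models in a field \cite{FP,Ba,CM}.
For the PM they are known when the surface coupling is treated as a free
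parameter \cite{DLR}. Our question leaves no such freedom: all couplings are
equal, $\beta$ is given, and only the boundary colors may be chosen.

A similar difficulty is overcome by Jahnel and K\"ulske \cite{JK}, building on
\cite{HK}. They represent the conditioned fuzzy PM as a diluted PM and compare
general dilutions with flat ones by monotonicity. At every $\beta$ above the
threshold, they then obtain a bad conditioning by choosing a flat dilution whose
density puts the hidden model at its first-order point. Conditionings which
compensate a bulk parameter also appear in \cite{EFS}.

\medskip
Here we use a similar tuning at the boundary of the nearest-neighbor PM. The main
result is Theorem \ref{main}, which confirms the belief above for every $d\ge3$
and all large $q$. We are not aware of an earlier proof that SSM in cubes fails
for the zero-field PM at any $\beta<\beta_c$.

\subsection{Strategy of proof and further results}

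The hidden system is the layer of spins next to a wall. We first show that a wall
of color $1$ orders this layer at some $\beta<\beta_c$ (Proposition \ref{wet}).
The free energy gained is tiny. We detect it without a cluster expansion, using
the fact that a fully ordered layer is itself a wall.

Next we dilute the wall by sites of color $2$. A small fixed density of such
sites destroys the order (Proposition \ref{dry}). This needs a bound on the free
energy of the wall (Proposition \ref{wallfe}), which we get by comparing
arbitrary dilutions of the PM with flat ones.

Finally we insert the sites of color $2$ in an order which keeps the dilution
flat on every scale. By a multiscale version of the chessboard argument of
Koteck\'y and Shlosman \cite{KS}, the layer is either mostly ordered or mostly
not, at every stage (Proposition \ref{gap}). At some stage the two behaviors must
therefore coexist.

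\section{Model and main results}

\subsection{The Potts model and its mixing properties}

Fix $d\ge3$ and put $D:=d-1$. For a finite set $\Lambda\subset\Z^d$ and a
boundary condition $\eta\in\{1,\dots,q\}^{\Z^d}$, let
\[
\mu_\Lambda^\eta(\sigma)\propto
\exp\Big(\beta\sum_{xy:\,\{x,y\}\cap\Lambda\ne\emptyset}1_{\sigma_x=\sigma_y}\Big),
\qquad \sigma=\eta\text{ off }\Lambda,
\]
where the sum is over nearest-neighbor edges. We write $\beta_c=\beta_c(d,q)$ for
the critical inverse temperature.

\begin{defn}\label{def}
(a) The PM has \textbf{SSM} at $\beta$ if there are $C,\gamma>0$ such that, for
arbitrarily large cubes $\Lambda$,
\[
|\mu_\Lambda^\eta(\mathcal A)-\mu_\Lambda^{\eta'}(\mathcal A)|
\le C|\Delta|e^{-\gamma\,\mathrm{dist}(y,\Delta)}
\]
whenever the event $\mathcal A$ depends only on the spins in
$\Delta\subset\Lambda$, and $\eta,\eta'$ differ only at $y$.

\noindent
(b) A \textbf{wall} is a coloring $\tau$ of $\Z^D\times\{0\}$. It is
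\textbf{bad} if the PM on the half-space $\Z^D\times\{1,2,\dots\}$, with the
spins at height $0$ frozen to $\tau$, has more than one Gibbs measure.
\end{defn}

The usual definitions of SSM ask for the bound in all cubes, or in all unions of
large cubes, so they imply (a).

We use the standard properties of the random-cluster representation \cite{Gr}. On
a finite graph, a set $\omega$ of open edges has weight
$w^{|\omega|}q^{k(\omega)}$, where $w=e^\beta-1$ and $k(\omega)$ is the number of
clusters. Coloring the clusters gives the PM. Given the spins, each edge with
equal endpoints is closed independently with probability $e^{-\beta}$. The
measure satisfies the FKG inequality. It increases stochastically with the edge
weights, also conditionally on the states of some edges, and it increases with
those states.

Let $\phi^0_\beta$ and $\phi^1_\beta$ be the free and wired measures on $\Z^d$,
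and let $\phi_{T,\beta}$ be the measure on the torus $T=(\Z/n\Z)^d$. Since
$\phi^1_\beta\le\phi^0_{\beta'}$ for $\beta<\beta'$, comparison with large boxes
gives
\begin{equation}\label{torus}
\begin{split}
\limsup_{n\to\infty}\phi_{T,\beta}(e\text{ open})
&\le\phi^0_{\beta_c}(e\text{ open})\qquad\text{for }\beta<\beta_c,\\
\liminf_{n\to\infty}\phi_{T,\beta}(e\text{ open})
&\ge\phi^1_{\beta_c}(e\text{ open})\qquad\text{for }\beta>\beta_c.
\end{split}
\end{equation}
From the theory of the bulk transition we need only the following result of
\cite{LMMRS}, see also \cite[Section 7.5]{Gr}.

\begin{thm}\label{bulk}
For fixed $d$, as $q\to\infty$,
\[
\beta_c-\tfrac1d\log q\to0,\qquad
\phi^0_{\beta_c}(e\text{ open})\to0,\qquad
\phi^1_{\beta_c}(e\text{ open})\to1.
\]
\end{thm}

From now on, constants depend only on $d$, and $q$ is large depending on $d$. In
particular $|\beta_c-\frac1d\log q|\le\frac12$. Unless stated otherwise,
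$\beta\in[\beta_c-2,\beta_c]$. Thus $\beta$ is large and $q\le e^{d(\beta+3)}$.

\subsection{The Potts model above a diluted wall}

For even $n$, let $\Lay:=(\Z/n\Z)^D$ and $N:=n^D$. We work on the cylinder
$V:=\Lay\times\{1,\dots,n-1\}$, with a wall $\tau$ on $\Lay\times\{0\}$ and a
free boundary at the top. Denote the Potts measure by $\mu_\tau$ and its
partition function by $Z(\tau)$. The constant wall of color $1$ is written
$\one$. For $S\subset T$, let $Z_S$ be the partition function of the subgraph
induced by $S$. Thus $Z_V$ describes the cylinder without a wall.

A \textit{cell} is a unit cube $(x+\{0,1\}^D)\times\{1\}$ in the first layer. It
is \textit{ordered} if all its spins equal $1$, \textit{disordered} if each of
its edges joins two different colors, and \textit{mixed} otherwise. Our order
parameter is
\[
X:=\frac1N\,\#\{\text{ordered cells}\}.
\]

We now construct the flat dilutions of $\one$. Put $\ell_0:=1$ and, for $k\ge1$,
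\[
m_k:=2^{k+5},\qquad L_k:=m_k^2,\qquad \ell_k:=L_k\ell_{k-1}.
\]
Let $n=2\ell_K$. For $k\le K$, a \textit{$k$-block} is a closed cube in $\Lay$ of
side $\ell_k$ with corners in $\ell_k\Z^D$. We identify $0$-blocks with cells.
For $k\ge1$, a $k$-block is made of $L_k^D$ blocks of level $k-1$, its
\textit{children}. A \textit{$k$-reflection} is a reflection in a hyperplane
$\{x_i=j\ell_k\}$.

Fix $1\le k_0<K$, and call the centers of the $k_0$-blocks \textit{seeds}. For
$k_0<k\le K$, label the children of one $k$-block by $0,\dots,L_k^D-1$, and carry
the labels to all other $k$-blocks by $k$-reflections. This is consistent because
$n/\ell_k$ is even. The \textit{address} of a seed $x$ is
\[
a(x)=(a_{k_0+1}(x),\dots,a_K(x)),
\]
where $a_k(x)$ is the label of the $(k-1)$-block containing $x$. Every address
occurs exactly once in each $K$-block.

Order the addresses lexicographically, with $a_{k_0+1}$ as the most significant
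digit. This is the digit reversal familiar from van der Corput sequences. For an
address $\alpha$, let $\tau_\alpha$ have color $2$ at the seeds with
$a(x)<\alpha$, and color $1$ everywhere else. Let $\tau_\infty$ have color $2$
exactly at all seeds. We obtain a chain of walls from $\one$ to $\tau_\infty$ in
which consecutive walls differ at $2^D$ sites.

\begin{prop}\label{gap} (Forbidden gap).
There is $k_0=k_0(d)$ such that, for all $K>k_0$ and all addresses $\alpha$,
\[
\mu_{\tau_\alpha}\big(\tfrac1{10}<X<\tfrac9{10}\big)\le e^{-2\sqrt n}.
\]
\end{prop}

We keep this value of $k_0$. The next three propositions concern the two ends of
the chain.

\begin{prop}\label{wet} (Order at the constant wall).
At $\beta=\beta_c-2$ the mean $\mu_\one(X)$ is less than $1/2$. There is
$c_0\in(0,1]$ such that at $\beta=\beta_c-c_0q^{-(d-1)/d}$ it is greater than
$1/2$ for all large even $n$.
\end{prop}

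\begin{prop}\label{wallfe} (Free energy of the wall).
There is a constant $C$ such that $Z(\one)\le e^{CN}Z_V$ for each
$\beta\in[\beta_c-2,\beta_c)$ and all large $n$.
\end{prop}

The point is that $C$ does not grow with $q$, although each wall edge carries a
coupling of order $\log q$.

\begin{prop}\label{dry} (Loss of order at the diluted wall).
For each $\beta\in[\beta_c-2,\beta_c)$ and all large $K$ we have
$\mu_{\tau_\infty}(X\ge\frac9{10})\le e^{-N}$.
\end{prop}

We can now state the main result. Let $\mathcal O$ be the event that all spins in
$Q:=\{0,1\}^D\times\{1\}$ equal $1$.

\begin{thm}\label{main}
For every $d\ge3$ there are $q_0$ and $c_0>0$ such that for every integer
$q\ge q_0$ there is $\beta_*\le\beta_c-c_0q^{-(d-1)/d}$ with the following
properties.

\medskip
(i) For every $\beta\in[\beta_*,\beta_c)$ there is a bad wall using only the
colors $1$ and $2$. It has Gibbs measures $\nu^+,\nu^-$ with
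$\nu^+(\mathcal O)-\nu^-(\mathcal O)\ge4/5$. At $\beta=\beta_*$ the wall can be
taken to be constant.

\medskip
(ii) SSM fails at every $\beta\in[\beta_*,\beta_c)$. More precisely, for every
$r\ge2$ there are a cube $\Lambda\supset Q$ of side $r$, a site $y$ with
$\mathrm{dist}(y,Q)\ge\lfloor r/2\rfloor$, and $\eta,\eta'$ differing only at
$y$, such that
\[
|\mu_\Lambda^\eta(\mathcal O)-\mu_\Lambda^{\eta'}(\mathcal O)|
\ge\frac1{3d\,r^{d-1}}.
\]

(iii) For every $\beta\in(\beta_*,\beta_c)$ there are infinitely many $n$ for
which some wall $\tau$ makes the spectral gap of the heat-bath Glauber dynamics
for $\mu_\tau$ at most $e^{-\sqrt n}$.
\end{thm}

\noindent\textbf{Remarks: }
1) WSM holds throughout $[\beta_*,\beta_c)$, so WSM does not imply SSM for the PM
in any dimension $d\ge3$. The theorem is false for $d=2$ by \cite{MOS}.

\noindent
2) The proof needs $q\ge q_0(d)$. We do not decide the question for small $q$,
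such as $d=q=3$. Nor do we claim that SSM holds for all $\beta<\beta_*$.

\noindent
3) One might try to choose the sites of color $2$ independently at random. For
$d=3$ they would act as a random field on a two-dimensional layer, which should
remove the coexistence \cite{AW}. This heuristic is our reason for using a
dilution which is flat on all scales. It plays no role in the proofs.

\section{Proofs}

We begin with three tools. First, let $Z_h(\tau)$ be the partition function of
the cylinder of height $h$, so that $Z(\tau)=Z_{n-1}(\tau)$. In the
random-cluster expansion, the colors of the wall only forbid open paths between
wall sites of different colors. Hence
\begin{equation}\label{mono}
Z_h(\tau)\le Z_h(\one).
\end{equation}
Second, recoloring $s$ wall sites changes the probability of any event by a
factor of at most $e^{2\beta s}$.

Third, suppose that $\tau$ is invariant under all $k$-reflections. Regard each
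vertical column as a single spin. Then $\mu_\tau$ is a nearest-neighbor measure
on $\Lay$ which is reflection positive for these reflections, since they are
reflections through sites. The chessboard estimate \cite{FILS,Bi} says that, for
a property $\mathcal P$ of $k$-blocks which is preserved by reflections,
\begin{equation}\label{chess}
\mu_\tau(s\text{ given $k$-blocks have }\mathcal P)
\le\mu_\tau(\text{all $k$-blocks have }\mathcal P)^{s/N_k},
\end{equation}
where $N_k:=(n/\ell_k)^D$. For $k=0$ this holds for every even $n$.

\subsection{Proof of Proposition \ref{gap}}

\textbf{Step 1: Mixed cells at the constant wall.} We claim that
\begin{equation}\label{z0}
z_0:=\mu_\one(\text{all cells are mixed})^{1/N}\le e^{-b\beta},
\qquad b:=2^{-d-1}.
\end{equation}
Let $\sigma$ be a coloring of the first layer. It acts as a wall for the layers
above. Comparing it with the coloring $\sigma\equiv1$ and using \eqref{mono}, we
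get
\[
\mu_\one(\sigma)\le
\exp\beta\big(\#\{\text{edges of the layer with equal ends}\}
+\#\{x:\sigma_x=1\}-dN\big).
\]
Split the layer into its monochromatic connected components $\Gamma$, and let
$|\partial\Gamma|$ count the edges of the layer which leave $\Gamma$. The right
side factorizes. A component of color $1$ contributes
$e^{-\beta|\partial\Gamma|/2}$. Any other component, summed over its color,
contributes at most
\[
q\,e^{-\beta|\Gamma|-\beta|\partial\Gamma|/2}
\le e^{3d}e^{\beta(d-|\Gamma|-|\partial\Gamma|/2)}.
\]
For a single site this bound equals $e^{3d}$. For $|\Gamma|\ge2$ it is at most
$e^{3d}e^{-\beta|\Gamma|/2}$. This is clear if $|\Gamma|\ge2d$. Otherwise
$\Gamma$ does not wind around $\Lay$, as $n=2\ell_K>2d$, and
$|\partial\Gamma|\ge4D-2\ge2d$. (We may assume $n>2d$ by increasing $k_0$.)

Call a site \textit{marked} in two cases: it has color $1$ and a neighbor in the
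layer of another color, or it has a color other than $1$ and a neighbor in the
layer of the same color. By the bounds above, each marked site costs a factor
$e^{-\beta/2}$. Every mixed cell contains a marked site, so if all cells are
mixed there are at least $2^{-D}N$ marked sites. There are at most $2^{dN}$
choices for the set of edges with equal ends together with the set of sites of
color $1$. Thus $z_0\le2^de^{3d}e^{-\beta2^{-d}}$, which gives \eqref{z0} for
large $\beta$.

\bigskip\noindent
\textbf{Step 2: Pure blocks.} For $k\ge1$, call a $k$-block \textit{mixed} if at
least $m_k$ of its children are mixed. A block which is not mixed is
\textit{pure}. Pure cells have a type, ordered or disordered. We show by
induction that pure $k$-blocks can be given types such that

\smallskip
(a) two pure $k$-blocks which share a face have the same type;

(b) in a pure $k$-block, the cells of its type make up a fraction at least
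$\prod_{j=1}^k(1-1/m_j)\ge9/10$ of all cells.
\smallskip

For $k=0$, (a) holds because $D\ge2$, so that a shared face contains an edge. Now
take a pure $k$-block. In each coordinate direction its children form $L_k$
slabs. Call a slab \textit{clean} if it contains no mixed child. Fewer than $m_k$
slabs in each direction fail to be clean.

By (a) at level $k-1$, all children in a clean slab have the same type. Clean
slabs in different directions intersect, and $D\ge2$, so all clean slabs have the
same type. We give this type to the block. Then (b) follows from
$m_k/L_k=1/m_k$. If two pure $k$-blocks share a face orthogonal to direction $i$,
choose a direction $j\ne i$. Since $2m_k<L_k$, some slab position in direction
$j$ is clean in both blocks. These two slabs contain children which share a face,
and (a) follows.

In particular, if all $2^D$ blocks of level $K$ are pure, then $X\ge9/10$ or
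$X\le1/10$.

\bigskip\noindent
\textbf{Step 3: Adding the dilution scale by scale.} Fix $\alpha$. For
$k\le k_0$ put $\tau^{(k)}:=\one$. For $k>k_0$, let $\tau^{(k)}$ have color $2$
exactly at the seeds with
\[
(a_{k_0+1}(x),\dots,a_k(x))<(\alpha_{k_0+1},\dots,\alpha_k).
\]
Then $\tau^{(K)}=\tau_\alpha$. The wall $\tau^{(k)}$ is invariant under
$k$-reflections, because these are also $j$-reflections for every $j\le k$.
Moreover, $\tau^{(k)}$ and $\tau^{(k-1)}$ differ only at seeds whose digits
before $a_k$ agree with those of $\alpha$. There are $L_k^D$ such seeds in each
$k$-block.

Let $z_k:=\mu_{\tau^{(k)}}(\text{all $k$-blocks are mixed})^{1/N_k}$. To bound
it, change the wall to $\tau^{(k-1)}$, choose $m_k$ mixed children in every
$k$-block, and apply \eqref{chess} at level $k-1$. This gives
\[
z_k\le\exp\big(2\beta L_k^D1_{k>k_0}\big)\,L_k^{Dm_k}\,z_{k-1}^{m_k}.
\]
Since $\sqrt{\ell_k}=m_k\sqrt{\ell_{k-1}}$, iteration and \eqref{z0} yield
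\[
\frac{-\log z_K}{\beta\sqrt{\ell_K}}\ge
b-\frac D\beta\sum_{k\ge1}\frac{\log L_k}{\sqrt{\ell_{k-1}}}
-\sum_{k>k_0}\frac{2L_k^D}{\sqrt{\ell_k}}.
\]
Both series converge, as $L_k=4^{k+5}$ and $\sqrt{\ell_k}=2^{k(k+11)/2}$. Choose
$k_0(d)$ so that the last sum is at most $b/4$. For large $\beta$ the middle term
is at most $b/4$ too. By Step 2 and \eqref{chess},
\[
\mu_{\tau_\alpha}\big(\tfrac1{10}<X<\tfrac9{10}\big)\le2^Dz_K
\le2^De^{-b\beta\sqrt{\ell_K}/2}\le e^{-2\sqrt n}
\]
for large $\beta$.\Cox

\subsection{Proof of Proposition \ref{wet}}

Dropping all interactions of the top layer shows that
$Z_{n-1}(\one)\ge q^NZ_{n-2}(\one)$. Hence, by \eqref{chess},
\[
\mu_\one(X)\le\Big(\frac{e^{\beta dN}Z_{n-2}(\one)}{Z_{n-1}(\one)}\Big)^{1/N}
\le\frac{e^{\beta d}}q,
\]
which is less than $1/2$ at $\beta=\beta_c-2$. For the second claim, let
$\beta<\beta_c<\beta'\le\beta_c+1$, $w':=e^{\beta'}-1$ and $H:=n-1$.

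\bigskip\noindent
\textbf{Step 1: An ordered layer is a wall.} Let $\phi_h$ be the random-cluster
measure at $\beta$ on the cylinder of height $h$, with the wall contracted to one
vertex. Let $\psi_h$ be the measure at $\beta'$ on the same graph with $N$ extra
edges, which join the top layer to the wall vertex. Write $Z_h=Z_h(\one)$ and
$Z_h'$ for the two partition functions, with weight $1$ for the cluster of the
wall. Then $Z_0=1$, $Z_0'=e^{\beta'N}$ and $Z_h\le Z'_h$.

Let $F$ consist of the $N$ wall edges of the first layer and the $DN$ edges
inside that layer. Opening all of $F$ merges the first layer with the wall, so
\[
Z_h\,\phi_h(F\text{ open})=w^{dN}Z_{h-1},\qquad
Z'_h\,\psi_h(F\text{ open})=(w')^{dN}Z'_{h-1}.
\]
The measure $\phi_{h-1}$ arises from $\phi_h$ by closing edges, and $\psi_{h-1}$
arises from $\psi_h$ by opening edges. Therefore $\phi_h(F\text{ open})$
increases in $h$ and $\psi_h(F\text{ open})$ decreases in $h$. Put $\phi:=\phi_H$
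and $\psi:=\psi_H$. Averaging the logarithms over $h=1,\dots,H$ gives
\begin{align*}
-\log\phi(F\text{ open})&\le\tfrac1H\log Z_H-dN\log w,\\
-\log\psi(F\text{ open})&\ge\tfrac1H(\log Z'_H-\beta'N)-dN\log w'.
\end{align*}
Since $\log(w'/w)\le2(\beta'-\beta)$, we conclude that
\begin{equation}\label{upper}
\frac1N\log\frac{\psi(F\text{ open})}{\phi(F\text{ open})}
\le2d(\beta'-\beta)+\frac{\beta'}H.
\end{equation}

\bigskip\noindent
\textbf{Step 2: A lower bound for the same ratio.} Define $\phi^\lambda$ and
$\psi^\lambda$ by multiplying the weight of each edge in $F$ by $e^\lambda$. The
derivative of $\log\phi^\lambda(F\text{ open})$ is the expected number of closed
edges in $F$, and $\phi^\lambda(F\text{ open})\to1$ as $\lambda\to\infty$. The
same holds for $\psi^\lambda$. Thus
\begin{equation}\label{integral}
\log\frac{\psi(F\text{ open})}{\phi(F\text{ open})}
=\int_0^\infty\sum_{e\in F}
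\big[\psi^\lambda(e\text{ open})-\phi^\lambda(e\text{ open})\big]\,d\lambda .
\end{equation}
Every bracket is nonnegative, because $\phi^\lambda\le\psi^\lambda$ when the
extra edges are regarded as closed under $\phi^\lambda$.

Let $\zeta$ be the $\phi$-probability that a given wall edge is closed, and let
$\varepsilon:=\phi_{T,\beta'}(e\text{ closed})$. The measure $\psi$ is
$\phi_{T,\beta'}$ conditioned to have all edges inside the layer at height $0$
open. So under $\psi^\lambda$ each edge is closed with probability at most
$\varepsilon$.

Fix $x$ in the first layer and let $g$ be the edge from $x$ to $x+e_d$. We have
$\phi^\lambda\le\phi(\,\cdot\,|F\text{ open})$, and under the latter measure $g$
is a wall edge of $\phi_{H-1}$. As $\phi_{H-1}\le\phi_H$, it follows that
$\phi^\lambda(g\text{ closed})\ge\zeta$.

Let $S_x$ be the set of the $s:=2d-1$ edges of $F$ at $x$. Let $U_x$ consist of
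the path $x,\ x+e_d,\ x+e_d+e_1,\ x+e_1$ and the wall edges of the $2D$
horizontal neighbors of $x$. These are $2d+1$ edges, none of them in $S_x$.
Couple $\omega\sim\phi^\lambda$ and $\omega'\sim\psi^\lambda$ so that
$\omega\le\omega'$. The event
\[
\mathcal G:=\{g\text{ is closed in }\omega,\ U_x\text{ is open in }\omega'\}
\]
has probability at least $\zeta-(2d+1)\varepsilon$.

We compare the conditional mean number of open edges in $S_x$ under
$\phi^\lambda$, given $\omega$ off $S_x$, with that under $\psi^\lambda$, given
$\omega'$ off $S_x$. The second is always at least the first. On $\mathcal G$ we
can say more. Put $u:=we^\lambda$ and $p:=u/(1+u)$.

In $\omega'$, all endpoints of edges of $S_x$ are joined to the wall off $S_x$,
so the conditional mean is at least $sp$. In $\omega$, the site $x$ has no open
edge outside $S_x$. The conditional mean is then largest when the other endpoints
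are all joined to each other. In that case the empty subset of $S_x$ has weight
$q$, a subset of size $j\ge1$ has weight $u^j$, and the mean equals
$sp(1+u)^s/((1+u)^s+q-1)$. For $\lambda\in[0,1]$ we have $1+u\le e^2q^{1/d}$.
Hence on $\mathcal G$ the two conditional means differ by at least
\[
\frac{sp\,(q-1)}{(1+u)^s+q-1}\ge c_1q^{-(d-1)/d}
\]
for a constant $c_1>0$.

Each edge of $F$ lies in at most two of the sets $S_x$. Restricting
\eqref{integral} to $\lambda\in[0,1]$ therefore gives
\begin{equation}\label{lower}
\frac1N\log\frac{\psi(F\text{ open})}{\phi(F\text{ open})}
\ge\frac{c_1}2\,q^{-(d-1)/d}\big(\zeta-(2d+1)\varepsilon\big).
\end{equation}

\bigskip\noindent
\textbf{Step 3: Conclusion.} Combine \eqref{upper} and \eqref{lower}. Let
$n\to\infty$, using \eqref{torus}, and then let $\beta'\downarrow\beta_c$. We get
\[
\limsup_{n\to\infty}\zeta\le(2d+1)\,\phi^1_{\beta_c}(e\text{ closed})
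+\frac{4d}{c_1}\,q^{(d-1)/d}(\beta_c-\beta).
\]
Take $\beta=\beta_c-c_0q^{-(d-1)/d}$ with $c_0$ small. By Theorem \ref{bulk} the
right side is less than $2^{-d}$ for large $q$. A cell is ordered if its $2^D$
wall edges are open, so $\mu_\one(X)\ge1-2^D\zeta>1/2$ for large $n$.\Cox

\subsection{Proof of Proposition \ref{wallfe}}

Regard the wall and $V$ together as the torus $T$, with edge set $E$. Let
$\kappa:=n^{-d}\log Z_T$, and note that $\kappa\ge\max\{\beta d,\log q\}$. For
$I\subset E$, let
\[
Z^I:=\sum_{\omega\subset I}w^{|\omega|}q^{k(\omega\cup(E\setminus I))}
\]
be the partition function with all edges outside $I$ contracted.

\bigskip\noindent
\textbf{Step 1: Comparison with flat dilutions.} For all $S\subset T$ and
$I\subset E$ we claim
\begin{equation}\label{flat}
Z_S\le e^{\kappa|S|},\qquad Z^I\le q\,e^{\kappa|I|/d}.
\end{equation}
The argument is Shapley's for convex games \cite{Sha}. Let $v$ be a function on
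the subsets of a finite set $R$, with $v(\emptyset)=0$. Assume that $v$ is
supermodular, meaning that $v(S\cup\{i\})-v(S)$ increases in $S\not\ni i$, and
that $v$ is invariant under a transitive group of permutations.

Order $R$ by independent uniform labels, and let $P_i$ be the set of predecessors
of $i$. Given the label of $i$, the set $P_i$ is a flat Bernoulli dilution of
$R\setminus\{i\}$. The increments $v(P_i\cup\{i\})-v(P_i)$ add up to $v(R)$, so
by symmetry each has mean $v(R)/|R|$. Replacing $P_i$ by $P_i\cap S$ can only
lower the increment, and the lowered increments add up over $i\in S$ to $v(S)$.
Hence $v(S)\le|S|\,v(R)/|R|$.

We apply this to $S\mapsto\log Z_S$ and to $I\mapsto\log(Z^I/q)$. The torus is
vertex-transitive and edge-transitive, so only supermodularity has to be checked.
Let $G(J)$ be the logarithm of the partition function of $T$ with couplings
$J_e\ge0$. For $e=xy$, the derivative $\partial G/\partial J_e$ equals
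$\frac1q+(1-\frac1q)\phi_J(x\leftrightarrow y)$, which is positive and increasing
in all couplings.

Adding a site to $S$ contributes $\log q$ and raises its couplings to $S$ from
$0$ to $\beta$. This increment increases with $S$. Further, $\log Z^I$ is the
limit as $M\to\infty$ of $G(\beta\text{ on }I,\ M\text{ off }I)-M|E\setminus I|$,
which is supermodular in $I$. This proves \eqref{flat}.

\bigskip\noindent
\textbf{Step 2: The interface above the wall.} Contract the wall to a vertex $o$.
Add a vertex $o'$, joined to each site of the top layer by a \textit{top edge}
which is always closed. Top edges correspond to the edges of $T$ between heights
$n-1$ and $0$.

Given $\omega$, remove the cluster of $o$. Let $A\subset V$ be the set of sites
which are not in the remaining graph component of $o'$. Let $\Pi$ be the set of
edges between $A\cup\{o\}$ and its complement. Both sides are connected, so $\Pi$
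is a minimal cutset between $o$ and $o'$, and it determines $A$. All edges of
$\Pi$ are closed, and their endpoints in $A$ belong to the cluster of $o$. Each
of the $N$ vertical lines meets $\Pi$, so $|\Pi|\ge N$.

Let $I$ be the set of edges with both endpoints in $A\cup\{o\}$. It is a subset
of $E$ containing no edge inside the wall. Opening all edges of $E\setminus I$
attaches $V\setminus A$ to the cluster of $o$ and changes no other cluster in
$A$. Hence the total weight of the configurations with a given $A$ is at most
$q^{-1}Z^IZ_{V\setminus A}$.

Let $j$ be the number of sites of $A$ in the first layer. Then $I$ contains $j$
wall edges and $\Pi$ contains $N-j$. Summing the degrees of the sites of $A$
gives
\[
2d|A|=2(|I|-j)+j+\big(|\Pi|-(N-j)\big),
\qquad\text{that is,}\qquad
|I|=d|A|-\tfrac12(|\Pi|-N).
\]
By \eqref{flat} and $\kappa\ge\beta d$, the weight of $A$ is at most
$e^{\kappa|V|-\beta(|\Pi|-N)/2}$.

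To count the cutsets we use \cite[Lemma 1]{Ti}: if a family of cycles generates
the cycle space of a graph, then for every partition of a minimal cutset into two
nonempty parts, some cycle of the family meets both parts. Here the cycle space
is generated by the vertical unit squares and the triangles through $o$ or $o'$.
Indeed, modulo these cycles every horizontal edge can be pushed down to $o$, and
any two neighboring vertical lines from $o$ to $o'$ become equivalent.

Thus $\Pi$ is connected in a graph whose degree is bounded in terms of $d$. It
also contains one of the $n$ edges of a fixed vertical line. So there are at most
$ne^{C_1t}$ cutsets of size $t$, and for large $\beta$
\begin{equation}\label{Zupper}
Z(\one)\le e^{\kappa|V|}\sum_{t\ge N}ne^{C_1t-\beta(t-N)/2}
\le2n\,e^{\kappa|V|+C_1N}.
\end{equation}

\bigskip\noindent
\textbf{Step 3: The cylinder without a wall.} Since $\beta<\beta_c$,
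\eqref{torus} and Theorem \ref{bulk} give
$\phi_{T,\beta}(e\text{ closed})\ge1/2$ for large $n$. There are $(d+1)N$ edges
which touch height $0$. By the FKG inequality and $e^\kappa\ge q$,
\[
Z_V=q^{-N}Z_T\,\phi_{T,\beta}(\text{all these edges are closed})
\ge2^{-(d+1)N}e^{\kappa|V|}.
\]
Together with \eqref{Zupper} this proves the proposition.\Cox

\subsection{Proof of Proposition \ref{dry}}

Consider a joint configuration of spins and open edges for the wall
$\tau_\infty$. Give color $1$ to the seeds and to all clusters attached to them.
This map into the joint configurations for the wall $\one$ is injective,
preserves weights and does not decrease $X$.

In the image, no open path joins a seed to a wall site which is not a seed. In
particular the following event $\mathcal N$ occurs: for every seed $x$, the
three-edge path
\[
(x,0),\ (x,1),\ (x+e_1,1),\ (x+e_1,0)
\]
contains a closed edge. Writing $\mathbb P$ for the joint law at the wall $\one$,
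we obtain
\begin{equation}\label{recolor}
Z(\tau_\infty)\,\mu_{\tau_\infty}(X\ge\tfrac9{10})
\le Z(\one)\,\mathbb P(\mathcal N,\ X\ge\tfrac9{10}).
\end{equation}

Put $\ell:=\ell_{k_0}$, and let $M:=N/\ell^D$ be the number of $k_0$-blocks. If
such a block contains no mixed cell, then its cells are all ordered or all
disordered. When $X\ge9/10$, at most $M/10$ blocks are entirely disordered. Hence
at least $2M/5$ blocks contain a mixed cell, or at least $2M/5$ blocks are
entirely ordered.

By \eqref{chess} and \eqref{z0}, the first alternative has probability at most
$2^M(\ell^De^{-b\beta})^{2M/5}$. In an entirely ordered block, all four sites of
the three-edge path have color $1$. Given the spins, this path contains a closed
edge with probability at most $3e^{-\beta}$, independently for different blocks.
So the second alternative and $\mathcal N$ occur together with probability at
most $(3e^{-\beta})^{2M/5}$.

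Since $\ell$ depends only on $d$, the probability on the right of
\eqref{recolor} is at most $e^{-c\beta N}$ for some $c>0$ and all large $\beta$.
Also $Z(\tau_\infty)\ge Z_V$. By Proposition \ref{wallfe},
\[
\mu_{\tau_\infty}(X\ge\tfrac9{10})\le e^{(C-c\beta)N}\le e^{-N}
\]
for large $q$.\Cox

\subsection{Proof of Theorem \ref{main}}

\textbf{Part (i): } Let $n=2\ell_K$. The mean $\mu_\one(X)$ is continuous in
$\beta$. It is also increasing, being the random-cluster expectation of $q^{-Y}$,
where $Y$ counts the clusters which meet $Q$ but not the wall. By Proposition
\ref{wet}, for large $K$ it equals $1/2$ at some
$\beta_K\in[\beta_c-2,\beta_c-c_0q^{-(d-1)/d}]$. We define
\[
\beta_*:=\liminf_{K\to\infty}\beta_K.
\]
By Proposition \ref{gap}, for large $K$, the inequality $\mu_\one(X)\ge1/2$
implies $\mu_\one(X\ge\frac9{10})\ge1/3$. Likewise $\mu_\one(X)\le1/2$ implies
$\mu_\one(X\le\frac1{10})\ge1/3$.

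Fix $\beta\in(\beta_*,\beta_c)$ and one of the infinitely many large $K$ with
$\beta_K\le\beta$. Let $\tau$ be the first wall in the chain from $\one$ to
$\tau_\infty$ with $\mu_\tau(X\ge\frac9{10})<1/3$. It exists by Proposition
\ref{dry}, and it is not $\one$. It differs from its predecessor at $2^D$ sites,
so
\[
\mu_\tau(X\ge\tfrac9{10})\ge\delta:=\tfrac13e^{-2^d\beta_c}.
\]
By Proposition \ref{dry} again, $\tau\ne\tau_\infty$ for large $K$. Proposition
\ref{gap} therefore applies to $\tau$. With
$\mathcal M:=\{\frac1{10}<X<\frac9{10}\}$ we arrive at
\begin{equation}\label{coex}
\mu_\tau(X\ge\tfrac9{10})\ge\delta,\qquad
\mu_\tau(X\le\tfrac1{10})\ge\delta,\qquad
\mu_\tau(\mathcal M)\le e^{-2\sqrt n}.
\end{equation}
For $\beta=\beta_*$ we use instead the wall $\one$ at the inverse temperatures
$\beta_K$, along a subsequence converging to $\beta_*$. Then \eqref{coex} holds
as well.

Let $\nu_K^+:=\mu_\tau(\,\cdot\,|X>\frac12)$ and
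$\nu_K^-:=\mu_\tau(\,\cdot\,|X\le\frac12)$. By \eqref{coex},
$\nu_K^+(X)-\nu_K^-(X)\ge4/5-o(1)$. Hence the two probabilities that some
particular cell is ordered differ by at least $4/5-o(1)$. Translate the wall and
both measures so that this cell becomes $Q$. By compactness, along a subsequence
the walls converge to a wall on $\Z^D$, and $\nu_K^\pm$ converge locally to
measures $\nu^\pm$ on the half-space with
$\nu^+(\mathcal O)-\nu^-(\mathcal O)\ge4/5$.

It remains to check the DLR equations. Let $\Delta$ be a finite subset of the
half-space, $\gamma_\Delta$ the Potts kernel in $\Delta$, and $f$ a local
function. Changing the spins in $\Delta$ changes $X$ by at most $2^D|\Delta|/N$.
So for large $K$ the indicator of $\{X>\frac12\}$ agrees off $\mathcal M$ with an
indicator which does not depend on the spins in $\Delta$. The DLR equation for
$\mu_\tau$ then gives
\[
|\nu_K^\pm(f)-\nu_K^\pm(\gamma_\Delta f)|
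\le2\|f\|_\infty\,\mu_\tau(\mathcal M)/\delta\to0.
\]
The kernel depends on finitely many spins and is continuous in $\beta$. Thus
$\nu^+$ and $\nu^-$ are Gibbs measures for the limiting wall.

\bigskip\noindent
\textbf{Part (ii): } Let
$\Lambda:=\{1-\lfloor r/2\rfloor,\dots,r-\lfloor r/2\rfloor\}^D\times\{1,\dots,r\}$.
By the DLR equations, $\nu^+(\mathcal O)$ and $\nu^-(\mathcal O)$ are averages of
$\mu_\Lambda^\eta(\mathcal O)$ over boundary conditions which all agree on the
wall. So for two such boundary conditions the probabilities of $\mathcal O$
differ by at least $4/5$.

Pass from one to the other by changing, one at a time, the $(2d-1)r^{d-1}$
boundary spins which are not on the wall. All of them are at distance at least
$\lfloor r/2\rfloor$ from $Q$. One of the steps changes the probability by at
least $\frac45(2d-1)^{-1}r^{1-d}\ge(3d\,r^{d-1})^{-1}$. This is incompatible with
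Definition \ref{def} (a).

\bigskip\noindent
\textbf{Part (iii): } Take the walls of \eqref{coex}, let each spin be updated at
rate one, and use the test function $1_{X>1/2}$. Its variance is at least$\delta^2$. For large $n$, it can change only at an update in the first layer
from a configuration in $\mathcal M$. Its Dirichlet form is therefore at most
$Ne^{-2\sqrt n}$. The spectral gap is at most $\delta^{-2}Ne^{-2\sqrt n}$, which
is less than $e^{-\sqrt n}$ for large $n$.\Cox

\end{document}
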